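\documentclass[12pt]{amsart}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\BV}{\mathsf{BV}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
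\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\title{Liouville Embeddings of Conic Bundles and Newton Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Liouville embedding problem for Hori--Vafa mirrors in every dimension. Let $\cY_f=\{uv=f(z)\}\subset\C^2\times(\C^*)^n$. For $f$ with smooth zero locus and $g$ nondegenerate, $\cY_f$ has a Liouville embedding into $\cY_g$ if and only if an affine lattice automorphism carries the Newton polytope of $f$ into that of $g$. The obstruction comes from a rigidity theorem for Lagrangians. Every closed exact aspherical spin Lagrangian in $\cY_f$ is a homotopy torus with zero Maslov class, and any two of them intersect. Each determines a lattice point of the Newton polytope, and its rank one local systems form the corresponding chart of the toric Calabi--Yau mirror.
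\end{abstract}

\maketitle

\section{Introduction}

Up to deformation, the Hori--Vafa mirror of $K_{\bP^1}$ is the case $k=2$ of the surface
\[
\cY_k=\{uv=z^k-1\}\subset\C^2\times\C^*.
\]
The SYZ fibration of $\cY_k$ has one chamber for each lattice point of $[0,k]$, and each chamber gives a torus chart of the mirror \cite{AAK}. For $k\le l$, the mirror of $\cY_k$ is an open subset of the mirror of $\cY_l$. On the symplectic side, open subsets should correspond to Liouville subdomains. Here this is easy to check.

\begin{prop}
For $k,l\ge1$, there is a Liouville embedding of $\cY_k$ into $\cY_l$ if and only if $k\le l$.
\end{prop}

\begin{proof}
If $k\le l$, move $l-k$ roots of the polynomial towards infinity (see Proposition~\ref{prop:transport}). Conversely, an embedding preserves intersection forms. The form on $H_2(\cY_k)$ is of affine type $A_{k-1}$ and has rank $k-1$, so $k\le l$.
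\end{proof}

This argument does not survive in higher dimensions. The Liouville domain of $\cY_k\times\C^*$ has zero intersection form, and it even embeds symplectically into a ball (Example~\ref{ex:segment}). Nevertheless, we shall see that Liouville embeddings still detect $k$, and in general the whole Newton polytope.

For a lattice polytope $P$, Abouzaid--Auroux--Katzarkov \cite{AAK} constructed the mirror of the conic bundle from a particular torus fibration. It is $\cX^\circ=\cX\setminus\{w=-1\}$, where $\cX$ is a toric Calabi--Yau whose fan is supported on the cone over $P\times\{1\}$, and $w$ is the height character. When $\cX$ is the canonical bundle of a toric Fano orbifold, Fang--Sun--Zhou \cite{FSZ} proved homological mirror symmetry for a Weinstein thickening of a topological skeleton of the conic bundle. Ganatra--Pomerleano \cite{GP} asked which manifolds occur as exact Lagrangians in conic bundles, and classified them in complex dimension three. Ganatra--Siegel \cite{GS} studied Liouville embeddings between divisor complements in projective space, and characterized them in a range of degrees.

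We want to recover $P$ and $\cX^\circ$ from all exact tori of the conic bundle, without choosing a fibration. Two difficulties arise.
\begin{enumerate}
\item The equivalence of \cite{FSZ} concerns a model of the affine variety, and only special polytopes.
\item Even given such an equivalence, an arbitrary exact torus need not be graded, and it might be mirror to complexes supported on the toric boundary of $\cX$.
\end{enumerate}
For (1), we embed every conic bundle into finite covers of the single variety $\{uv=1+z_1+\dots+z_n\}$, whose mirror symmetry is known \cite{ASy,Gam,Pom}. These covers correspond to lattice simplices, and a lattice polytope is the intersection of the lattice simplices containing it. For (2), we combine the ring structure of symplectic cohomology with the quasi-dilation of \cite{GP}.

Let $N$ be a lattice of rank $n\ge1$. Put $M=\Hom(N,\Z)$ and $\T=\Hom(N,\C^*)$. A nonzero Laurent polynomial $f=\sum_{q\in N}a_qz^q$ has Newton polytope $P_f$ and conic bundle
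\[
\cY_f=\{uv=f(z)\}\subset\C^2\times\T .
\]
We call $f$ \emph{smooth} if $0$ is a regular value of $f$ on $\T$. We call it \emph{nondegenerate} if its truncation to every face of $P_f$, including $P_f$ itself, is smooth. The polytopes need not be full-dimensional.

\begin{theorem}\label{thm:embedding}
Let $f$ and $g$ be smooth. If there is a Liouville embedding of $\cY_f$ into $\cY_g$, then an affine automorphism of $N$ carries $P_f$ into $P_g$. If $g$ is nondegenerate, the converse holds.
\end{theorem}

No condition is imposed on the homotopy class of the embedding.

\begin{cor}\label{cor:torelli}
For smooth $f$, the symplectomorphism type of the Liouville completion of $\cY_f$ determines $P_f$ up to affine automorphisms of $N$. For nondegenerate $f$ this is a complete invariant.
\end{cor}

We call a closed connected exact spin Lagrangian $L\subset\cY_f$ \emph{essential} if its fundamental class has nonzero image in $H_{n+1}(\pi_1(L);\Q)$. This holds whenever $L$ is aspherical, or has a map of nonzero degree to an aspherical manifold. Put $\check L=\Hom(\pi_1(L),\C^*)$.

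For $q\in N$, let $\cX_q$ be the affine toric variety of the ray through $(q,1)\in N\oplus\Z$, and put $\cX_q^\circ=\cX_q\setminus\{w=-1\}$. These charts all contain the same open set $\{w\neq0,-1\}$.

\begin{theorem}\label{thm:lagrangians}
Let $f$ be smooth, and let $L,L'\subset\cY_f$ be essential.
\begin{enumerate}
\item We have $\pi_1(L)\cong\Z^{n+1}$, this group surjects onto $\pi_1(\T)$, and the universal cover of $L$ is rationally acyclic. The Maslov class of $L$ vanishes. In particular, an aspherical $L$ is a homotopy torus.
\item We have $[L]=\pm[L']\ne0$ in $H_{n+1}(\cY_f;\Z)$. The two Lagrangians intersect, in at least $2^{n+1}$ points if they are transverse.
\item To each $L$ one can assign a Hamiltonian isotopy invariant $\nu_f(L)\in P_f\cap N$ and an isomorphism $\check L\cong\cX^\circ_{\nu_f(L)}$ with the following property. If $\xi\in\check L$, $\xi'\in\check L'$ and $w(\xi)\neq0$, then
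\[
HF^*((L,\xi),(L',\xi'))\ne0\quad\Longleftrightarrow\quad \xi=\xi'.
\]
\item Every vertex of $P_f$ equals $\nu_f(L)$ for some exact torus $L$. If $f$ is nondegenerate, so does every lattice point of $P_f$.
\end{enumerate}
\end{theorem}

So for nondegenerate $f$, the charts obtained from all exact tori are precisely the charts in the SYZ construction. Parts (1) and (2) are analogues of the results on nearby Lagrangians in cotangent bundles \cite{FSS,Abo12,Kra}.

\begin{rem}
The closest earlier result is that of \cite{GP}: for $n=2$ and connected discriminant, a closed oriented exact Lagrangian is $T^3$ or $\#^k(S^1\times S^2)$. Their proof also combines the quasi-dilation with relations in $SH^0$. Reading wall-crossing maps from the Floer cohomology of two tori goes back to \cite[Lecture~11]{Sei13} and \cite{PT}. Constraining all Lagrangians by means of mirror symmetry follows \cite{ASm,ShS}.
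\end{rem}

\begin{rem}
We neither assume nor prove homological mirror symmetry for a general $\cY_f$. We also do not assert that $\nu_f(L)$ determines the Hamiltonian isotopy class of $L$.
\end{rem}

\subsection{Structure of the paper}
Section~\ref{sec:floer} states the results that we quote. Section~\ref{sec:A} constructs the embeddings and a family of standard tori. Section~\ref{sec:B} describes the mirror when the polytope is a simplex, and Section~\ref{sec:essential} analyzes essential Lagrangians in that case. Section~\ref{sec:label} defines $\nu_f$, proves the two theorems, and ends with examples.

\section{Floer-theoretic background}\label{sec:floer}

Coefficients are in $\C$ unless indicated, and $d=n+1$.

\begin{defi}
A \emph{Liouville embedding} of a Liouville domain $(D,\lambda)$ into an exact symplectic manifold $(Y,\lambda')$ of the same dimension is a smooth embedding $j$ such that $j^*\lambda'-c\lambda$ is exact for some constant $c>0$.
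\end{defi}

Consider closed exact spin Lagrangians with finite rank local systems, in Liouville domains or Stein manifolds. Their Floer cohomology, with its product, is unchanged by exact isotopies. It is also unchanged by Liouville embeddings, by the maximum principle \cite[Lem.~7.2]{ASe}. We have
\[
HF^*((L,E),(L,E'))=H^*(L;\Hom(E,E')).
\]
Rank one objects which are isomorphic up to shift have the same complex homology class up to sign, since that class is the image of the unit under the open-closed map.

\begin{theorem}[\cite{CDGG,GPS,Abo10,Gan}]\label{thm:CO}
Let $Y$ be a graded Weinstein manifold of finite type. The cocores split-generate the wrapped Fukaya category $\cW(Y)$, including its compact objects with finite rank local systems. The closed-open map $\CO\colon SH^*(Y)\to HH^*(\cW(Y))$ is a ring isomorphism.
\end{theorem}

Let $L\subset Y$ be a closed connected exact spin Lagrangian of dimension $d$, and put $\pi=\pi_1(L)$. Viterbo restriction and Viterbo's theorem \cite{Rit,Abo15} give a unital map of $\Z/2$-graded BV algebras
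\begin{equation}\label{eq:viterbo}
SH^*(Y)\longrightarrow H_{d-*}(\cL L),
\end{equation}
compatible with free homotopy classes of loops. We write $\BV$ for the BV operator. A class in $SH^0(Y)$ contributes to the component $\cL_{[g]}L$ in homological degree $d\pm\mu(g)$, where $\mu$ is the Maslov class.

Intersection with the based loop space is a ring map \cite{CS}. Applying it to \eqref{eq:viterbo} and projecting to $H_0(\Omega L)$, we get a ring map with central image
\[
\rho_L\colon SH^0(Y)\longrightarrow \C[\pi],\qquad \rho_L(a)=\sum_g a_g\, g .
\]
Concretely, evaluation at the base point sends the part of $a$ in $H_d(\cL_{[g]}L)$ to $\bigl(\sum_{h\in[g]}a_h\bigr)[L]$. In particular, $\mu(g)=0$ whenever $a_g\neq0$.

If $\mu=0$ and $E$ is a finite-dimensional representation of $\pi$, then
\begin{equation}\label{eq:CO}
\CO(a)=\rho_L(a)|_E\quad\text{in }HF^0((L,E),(L,E))=\End_\pi(E).
\end{equation}
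This standard compatibility holds because restriction preserves the $SH^*$-module structure \cite[Thm.~9.8]{Rit}, and in $T^*L$ both sides count the same half-cylinders with boundary on $L$. See \cite{Abo15,Ton}.

We grade $\cY_f$ by the holomorphic volume form $\Omega$ extending $d\log u\wedge d\log z_1\wedge\dots\wedge d\log z_n$. We need two results specific to conic bundles.

\begin{theorem}[Quasi-dilation, \cite{GP}]\label{thm:GP}
If $f$ is smooth, some unit of $SH^0(\cY_f)$ lies in the image of $\BV$.
\end{theorem}

\begin{theorem}[The local model, \cite{ASy}; see also \cite{Gam,Pom}]\label{thm:local}
Let $W=\{uv=1+z_1+\dots+z_n\}$. The positive real locus $L_0\cong\R^d$ split-generates $\cW(W)$. The ring $HW^*(L_0,L_0)$ is concentrated in degree zero and is isomorphic to
\[
A=\C[x_0,\dots,x_n][s^{-1}],\qquad w=x_0\cdots x_n,\quad s=1+w .
\]
\end{theorem}

\section{Liouville structures on conic bundles}\label{sec:A}

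A \emph{potential} on $\cY_f$ is a smooth exhausting strictly plurisubharmonic function $\Phi$. It defines the Liouville form $\lambda_\Phi=-d^c\Phi$. The standard choice is
\[
\Phi_{\rm st}=|u|^2+|v|^2+\sum_i(|z_i|^2+|z_i|^{-2}).
\]
It has finitely many critical values on $\cY_f$, and we let $D_f$ be a sublevel set above all of them. The statements in the introduction refer to this structure. In particular, a Liouville embedding of $\cY_f$ means one of $D_f$. The Liouville flow moves any closed exact Lagrangian into $D_f$ by an exact isotopy.

The Zariski open set $\{u\ne0\}\cong\C^*\times\T$ surjects onto $\pi_1(\cY_f)$. The loop in the factor $\C^*$ is contractible over any zero of $f$. Hence
\begin{equation}\label{eq:pi1}
\pi_1(\cY_f)=\pi_1(\T)\qquad\text{if $f$ is not a monomial.}
\end{equation}

\subsection{Changing the potential}

Suppose that two potentials $\Phi',\Phi$ agree outside a compact set. Moser's argument along the segment from $\Phi'$ to $\Phi$ gives a compactly supported isotopy. Its final map $\psi$, which we call the \emph{Moser map}, makes $\psi^*\lambda_\Phi-\lambda_{\Phi'}$ exact. It depends smoothly on parameters.

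\begin{lemm}\label{lem:graft}
Let $\Phi$ be a potential and let $K\subset\{\Phi<C-1\}$ be compact. Let $\Psi$ be a smooth function which is strictly plurisubharmonic on $\{\Phi\le C+1\}$. For small $\epsilon>0$ there is a potential equal to $\epsilon\Psi+C$ near $K$, and equal to $\Phi$ outside a compact set. The construction works in compact families.
\end{lemm}

\begin{proof}
Choose $\epsilon$ with $\epsilon|\Psi|<1/4$ on $\{\Phi\le C+1\}$. On this set take a regularized maximum of $\epsilon\Psi+C$ and $\Phi$, and extend it by $\Phi$.
\end{proof}

\subsection{Embeddings from inclusions of polytopes}

A \emph{family} is a piecewise smooth path $(f_t,\Phi_t)$, $t\in[0,1]$, of the following kind. The $f_t$ are smooth Laurent polynomials with exponents in a fixed finite set. Each $\Phi_t$ is a potential on $\cY_{f_t}$, and together they define a proper function on the total space. The Newton polytope is allowed to jump.

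If $c$ is a regular value of $\Phi_{t_0}$, the sets $\{\Phi_t\le c\}$ form a deformation of Liouville domains for $t$ near $t_0$. For any deformation $D_t$ of Liouville domains there are continuous families of Liouville embeddings $D_{t_0}\to D_t$ and $D_t\to D_{t_0}$, equal to the identity at $t_0$. To obtain them, identify the completions by \cite[Prop.~11.8]{CE} and shrink by the Liouville flow.

\begin{prop}\label{prop:transport}
Let $f$ be smooth, let $g$ be nondegenerate, and suppose $P_f\subset P_g$. Let $\Phi,\Phi'$ be potentials on $\cY_f,\cY_g$, and let $D$ be a regular sublevel set of $\Phi$. Then there are a family from $(f,\Phi)$ to $(g,\Phi')$ and a continuous family of Liouville embeddings $j_t\colon D\to\cY_{f_t}$, with $j_0$ the inclusion.
\end{prop}

\begin{proof}
Such families can be concatenated, since $j_1(D)$ lies in a regular sublevel set. The nondegenerate polynomials with polytope $P_g$ form a Zariski open subset of $\C^{P_g\cap N}$. So the complex line through $f$ and $g$ contains a path from $f$ to $g$ which lies in this subset for $t>0$. It is therefore enough to treat three kinds of steps.

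\emph{(i) Changing the potential with $f$ fixed.} Let $\Phi_t$ be the segment from $\Phi$ to the new potential. Apply Lemma~\ref{lem:graft} to $\Phi_t$, with $K=D$ and $\Psi=\Phi$. The Moser maps restrict to Liouville embeddings $D\to(\cY_f,\lambda_{\Phi_t})$. For $t=0$, every potential on the Moser segment is an increasing affine function of $\Phi$ near $D$. Running the Moser isotopy from an intermediate time to the end therefore connects the embedding at $t=0$ to the inclusion, through Liouville embeddings.

\emph{(ii) A short initial part of the path.} Use $\Phi_{\rm st}$ and the deformation of a regular sublevel set.

\emph{(iii) A path of nondegenerate polynomials with polytope $P_g$.} Let $V$ be a smooth projective toric variety whose fan refines the normal fan of $P_g$. The closure $Z_t\subset V$ of $\{f_t=0\}$ is smooth and transverse to all torus orbits \cite{Kho}. In the blow-up of $V\times\bP^1_u$ along $Z_t\times\{0\}$, the complement of the strict transform of the toric boundary is $\cY_{f_t}$. These boundaries form a family of simple normal crossings divisors.

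The strict transform of $V\times\{0\}$ is ample relative to $V\times\bP^1$. Add to it a large multiple of the pullback of $H+V\times\{\infty\}$, where $H$ is an effective ample divisor on $V$ whose support is the toric boundary. The result is an effective ample divisor whose support is the whole boundary. Let $\sigma_t$ be its defining section, and choose a smooth family of positively curved metrics. The potentials $-\log\|\sigma_t\|$ have no critical points near the boundary, by the local estimate of \cite[Lem.~8]{SS}, which is uniform in $t$. Their large sublevel sets form a deformation of Liouville domains.
\end{proof}

The embedding $j_1$ commutes up to homotopy with the projections to $\T$. It also preserves Maslov classes, because $\Omega$ varies continuously with $f_t$.

\subsection{Standard tori}

Let $\Log\colon\T\to M_\R$ be the logarithm of the absolute value. We say that $q\in N$ \emph{dominates $f$ at $r\in M_\R$} if
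\[
|a_q|e^{\langle r,q\rangle}>\sum_{q'\ne q}|a_{q'}|e^{\langle r,q'\rangle}.
\]
Every vertex of $P_f$ dominates at some $r$. For such an $r$, consider the torus
\[
T_{f,r}=\{|u|=1,\ \Log z=r\}\subset\cY_f .
\]

\begin{lemm}\label{lem:tori}
For any potential $\Phi$, there is a potential $\Phi'$ equal to $\Phi$ outside a compact set and with $d\Phi'=0$ at every point of $T_{f,r}$. The Moser map takes $T_{f,r}$ to an exact Lagrangian torus $L_{f,r}\subset(\cY_f,\lambda_\Phi)$, well defined up to exact isotopy. These tori can be chosen continuously along any path $(f_t,\Phi_t,r_t)$.
\end{lemm}

\begin{proof}
Since $f$ has no zero on $\Log^{-1}(r)$, there is a smooth function $\eta$ on $\T$ equal to $\log|f|^2$ near that set. On $\C^2\times\T$ put
\[
\Psi=B\,|\Log z-r|^2+|u|^2+e^{-\eta}|v|^2 .
\]
The Levi form of the last term is $e^{-\eta}\bigl(|dv-v\,\partial\eta|^2-|v|^2\,\partial\bar\partial\eta\bigr)$, and its second summand involves only $dz$. So $\Psi$ is strictly plurisubharmonic on any given compact set once $B$ is large.

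On $\cY_f$ near $T_{f,r}$ we have $\Psi=B|\Log z-r|^2+|u|^2+|u|^{-2}$, which is critical along $T_{f,r}$. Lemma~\ref{lem:graft} now gives $\Phi'$, also along paths. The form $\lambda_{\Phi'}$ vanishes on $T_{f,r}$, so this torus is an exact Lagrangian. The possible $\Phi'$ form a convex set, which proves uniqueness.
\end{proof}

The torus $L_{f,r}$ surjects onto $\pi_1(\T)$. Its Maslov class vanishes and $\int_{L_{f,r}}\Omega\neq0$, because $\Omega$ has constant phase on $T_{f,r}$.

\section{Simplices as covers of the local model}\label{sec:B}

Write $z_i=Z_i/Z_0$ on $W$. The symmetric group $S_{n+1}$ acts on $W$ by permuting the $Z_i$ and fixing $u$ and $Z_0v$. We give $W$ the invariant potential $\sum_\sigma\sigma^*\Phi_{\rm st}$, which comes from a closed affine embedding. Let $e_i\in\pi_1(W)=\Z^n$ be the loop rotating $Z_i$. Then $\sum_{i=0}^n e_i=0$, and $S_{n+1}$ permutes the $e_i$.

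Since $L_0$ is contractible, the homotopy classes of chords define a grading $A=\bigoplus_{m\in\Z^n}A_m$. The isomorphism $\CO\colon SH^0(W)\to A$ respects it.

\begin{lemm}\label{lem:cover}
Let $p\colon W'\to W$ be the connected cover with finite deck group $\Gamma$, a quotient of $\Z^n$. The lifts $L_\alpha$ of $L_0$, for $\alpha\in\Gamma$, split-generate $\cW(W')$. Their endomorphism algebra is concentrated in degree zero and equals
\[
\Lambda=\bigoplus_{\alpha,\beta\in\Gamma}\ \bigoplus_{m\mapsto\beta-\alpha}A_m .
\]
\end{lemm}

\begin{proof}
Pull back the Weinstein structure and the Floer data. Chords and discs lift uniquely once one point is lifted, which gives the formula. For the same reason $K\mapsto p^{-1}(K)$ defines a functor $\cW(W)\to\cW(W')$. It shows that the $L_\alpha$ split-generate the preimages of the cocores of $W$. The components of these preimages are all the cocores of $W'$.
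\end{proof}

\begin{lemm}\label{lem:grading}
The element $s$ is homogeneous of degree zero. After renumbering, there is a sign $\varepsilon$ such that each $x_i$ is homogeneous of degree $\varepsilon e_i$.
\end{lemm}

\begin{proof}
In a $\Z^n$-graded domain, every factor of a nonzero homogeneous element is homogeneous. In particular the unit $s$ is homogeneous. The torus defining the grading therefore rescales $s$, and it must preserve the set $\{1\}$ of critical values of $s$. So $s$ and $w$ have degree zero, and each $x_i$ is homogeneous, say of degree $\epsilon_i$.

Suppose that the $\epsilon_i$ do not generate $\Z^n$. Then they vanish in some nontrivial finite quotient $\Gamma$. For this cover the $L_\alpha$ are mutually orthogonal. Hence a nonzero indecomposable object has nonzero Floer cohomology with exactly one $L_\alpha$. But the preimage of a standard torus is connected, graded and invariant under $\Gamma$, which is a contradiction.

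The units of $A$ are the elements $cs^k$ with $c\in\C^*$. Using the critical value again, any automorphism of $A$ sends $s$ to $s^{\pm1}$. It therefore permutes the $x_i$ up to units. Applying this to the action of $S_{n+1}$ on $SH^0(W)$ shows that the set $\{\epsilon_i\}$ is invariant.

A nonzero orbit in $\Z^n=\Z^{n+1}/(1,\dots,1)$ has at least $n+1$ elements, with equality only for the orbits $\{ke_i\}$. Since the $\epsilon_i$ generate, they form such an orbit with $k=\pm1$.
\end{proof}

From now on we multiply the usual identification $\pi_1(\T)=M$ by $\varepsilon$, so that $x_i$ has degree $e_i$. For $n=1$ either sign is allowed, and we fix it in the proof of Lemma~\ref{lem:standard}.

Let $\Delta=\conv(q_0,\dots,q_n)$ be a full-dimensional lattice simplex in $N_\R$. The polynomial $f_\Delta=\sum_i z^{q_i}$ is nondegenerate. The variety $W_\Delta=\cY_{f_\Delta}$ covers $W$ by
\[
(u,v,z)\longmapsto(u,\ vz^{-q_0},\ z^{q_1-q_0},\dots,z^{q_n-q_0}),
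\]
and we give it the pulled back potential. On fundamental groups this map is the inclusion $M\subset\Z^n$ given by $m\mapsto(\langle m,q_i-q_0\rangle)_{i=1}^n$.

For $m\in M$ put $\chi^m=\prod_{i=0}^n x_i^{\langle m,q_i\rangle}\in A[w^{-1}]$. This element has degree $m$, and
\begin{equation}\label{eq:ADelta}
A_\Delta:=\bigoplus_{m\in M}A_m=\bigoplus_{m\in M}\chi^m\,w^{-\min_\Delta m}\,\C[s^{\pm1}] .
\end{equation}
Thus $A_\Delta$ is the toric ring of the cone over $\Delta\times\{1\}$, with $1+w$ inverted. In particular it is finitely generated.

\begin{prop}\label{prop:points}
There is an isomorphism of $M$-graded rings $SH^0(W_\Delta)\cong A_\Delta$.

Let $K$ be a compact brane in $W_\Delta$ with $HF^{<0}(K,K)=0$ and $HF^0(K,K)=\C$. Let $x(K)\in\Spec A_\Delta$ be the point defined by $\CO\colon A_\Delta\to HF^0(K,K)$. For two such branes:
\begin{enumerate}
\item if $x(K)\ne x(K')$, then $HF^*(K,K')=0$;
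\item if $x(K)=x(K')$ and $w\ne0$ at this point, then $K$ is isomorphic to a shift of $K'$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:CO} and Lemma~\ref{lem:cover}, $SH^0(W_\Delta)$ is the center of $\Lambda$. Since $A$ is a domain and every $A_m$ is nonzero, the center is the diagonal copy of $A_\Delta$. The map $\CO$ preserves homotopy classes, so the isomorphism is graded.

The two actions of $A_\Delta$ on $HF^*(K,K')$ agree, which gives (1).

For (2), each graded piece of $A[w^{-1}]$ contains a unit. Hence $\Lambda[w^{-1}]$ is a matrix algebra over $A_\Delta[w^{-1}]$. As $w$ acts invertibly on $K$, this object corresponds to a bounded complex of $A_\Delta[w^{-1}]$-modules. Its cohomology modules are sums of copies of the residue field at $x(K)$. If they occupied more than one degree, a nonzero map from the top one to the bottom one would give a self-extension of negative degree. So there is only one, and it is a single residue field because $HF^0(K,K)=\C$. The same holds for $K'$.
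\end{proof}

\section{Essential Lagrangians}\label{sec:essential}

In this section $L\subset W_\Delta$ is essential. We write $\pi=\pi_1(L)$, $\widetilde L$ for the universal cover, and $\rho=\rho_L\colon A_\Delta\to\C[\pi]$. If $a$ has degree $m$, every element of $\supp\rho(a)$ maps to $m\in M$. For a free abelian group $H$, we write $y^h$ for the monomial of $h\in H$ in $\C[H]$.

\subsection{The support of the Viterbo map}

Part (2) of the next lemma is a homological version of an argument of Gottlieb \cite{Got}.

\begin{lemm}\label{lem:support}
Let $a\in A_\Delta$.
\begin{enumerate}
\item If $a$ lies in the image of $\BV$, then $\supp\rho(a)$ is disjoint from every finite normal subgroup $F\subset\pi$.
\item Every $g\in\supp\rho(a)$ acts trivially on $H_*(\widetilde L;\C)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) For $g\in F$, the component $\cL_{[g]}L$ maps to the space of contractible loops in $B(\pi/F)$. The inclusion of the constant loops into this space is a weak equivalence, so $\BV$ vanishes on its homology. Thus $\bigl(\sum_{h\in[g]}a_h\bigr)[L]$ maps to zero in $H_d(\pi/F;\C)=H_d(\pi;\C)$. Since $L$ is essential and $\rho(a)$ is central, $a_g=0$.

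(2) The conjugacy class of $g$ is finite, so its centralizer $C$ has finite index. We have $\cL_{[g]}L=\mathcal P_g/C$, where $\mathcal P_g$ is the space of paths in $\widetilde L$ from a point to its $g$-translate.

As $a_g\ne0$, some class in $H_d(\mathcal P_g/C;\Q)$ has nonzero image in $H_d(L;\Q)$. By Thom's theorem there is a closed oriented $d$-manifold $Z\to\mathcal P_g/C$ such that $Z\to\widetilde L/C$ has nonzero degree. Let $\widetilde Z\to\mathcal P_g$ be the induced cover. Evaluation at the starting point gives a proper map $e\colon\widetilde Z\to\widetilde L$ of nonzero degree. By Poincar\'e duality it is surjective on complex homology. The paths themselves give a homotopy from $e$ to $g\circ e$, so $g$ acts trivially.
\end{proof}

\begin{prop}\label{prop:virtual}
The space $\widetilde L$ is rationally acyclic, and the Maslov class of $L$ vanishes. The map $\pi\to M$ is surjective. There is a finite normal subgroup $F'\subset\pi$ with $\pi/F'\cong\Z^d$.
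\end{prop}

\begin{proof}
Let $G\subset\pi$ be the subgroup generated by the supports of all elements of $\rho(A_\Delta)$. It is normal and finitely generated, and its elements have finite conjugacy classes. So its center has finite index, its torsion elements form a finite characteristic subgroup $F$, and $\bar G=G/F$ is free abelian \cite{Neu}. Let $\bar\rho\colon A_\Delta\to\C[\bar G]$ be the induced map.

The unit $\bar\rho(s)$ is a monomial $cy^\gamma$. Here $\gamma$ maps to $0\in M$ and is fixed under conjugation by $\pi$. By Theorem~\ref{thm:GP}, some power of $s$ lies in the image of $\BV$. Its image under $\bar\rho$ has zero constant term, by Lemma~\ref{lem:support}(1). Therefore $\gamma\ne0$, and
\[
\bar\rho(w)=cy^\gamma-1\ne0 .
\]
For $m\in M$ and large $k$, the elements $\chi^{\pm m}w^k$ lie in $A_\Delta$ and have product $w^{2k}$. So their images are nonzero. It follows that $\bar G\to M$ is surjective. Its kernel contains $\gamma$, so $\bar G$ has rank at least $d$.

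Choose a subgroup $\Z^d\subset G$. It acts freely on $\widetilde L$, and trivially on its homology by Lemma~\ref{lem:support}(2). Let $k$ be maximal with $H_k(\widetilde L;\C)\neq0$. The Cartan--Leray spectral sequence gives
\[
H_{d+k}(\widetilde L/\Z^d;\C)\cong H_k(\widetilde L;\C)\neq0 .
\]
Since $\widetilde L/\Z^d$ is a connected $d$-manifold, we conclude that $k=0$ and that it is compact. So $\Z^d$ has finite index in $\pi$, and $\bar G$ has rank exactly $d$. The Maslov class vanishes on $G$, hence on $\pi$.

Finally, $\pi$ acts on $\bar G$ through a finite group. It fixes $\gamma$ and acts trivially on the quotient $M$, so the action is unipotent and therefore trivial. Thus the center of $\pi/F$ has finite index. By Schur's theorem the commutator subgroup of $\pi/F$ is finite, and hence so is that of $\pi$. Take $F'$ to be the kernel of $\pi\to H_1(L;\Z)/\text{torsion}$.
\end{proof}

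\subsection{Torus charts}

\begin{prop}\label{prop:chart}
We have $\pi\cong\Z^d$, and $\rho(s)=cy^\gamma$ for a generator $\gamma$ of $\ker(\pi\to M)$. The element $\rho(w)$ is prime. There is a unique $\nu_\Delta(L)\in\Delta\cap N$ such that, for all $m\in M$,
\begin{equation}\label{eq:chart}
\rho(\chi^m)=(\text{a monomial of degree }m)\cdot\rho(w)^{\langle m,\nu_\Delta(L)\rangle}.
\end{equation}
The map $\rho$ extends to an isomorphism $\cO(\cX^\circ_{\nu_\Delta(L)})\cong\C[\pi]$.
\end{prop}

\begin{proof}
Put $H=\pi/F'$ and $\check H=\Hom(H,\C^*)$. Let $E$ be an irreducible finite-dimensional representation of $\pi$. For $\xi\in\check H$, the central element $\rho(a)$ acts on $E\otimes\xi$ by a scalar. This scalar is the value at $\xi$ of
\[
\rho_E(a)=\frac1{\dim E}\sum_g a_g\operatorname{tr}_E(g)\,y^{gF'}\in\C[H].
\]
So $\rho_E$ is a map of $M$-graded rings. By Theorem~\ref{thm:GP} and Lemma~\ref{lem:support}(1), the monomial $\rho_E(s)$ is not constant. Hence $\rho_E$ is injective on $\C[s^{\pm1}]$. Every nonzero homogeneous element of $A_\Delta$ divides a nonzero element of $\C[s^{\pm1}]$, so $\rho_E$ is injective.

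Since $L$ has zero Maslov class, $(L,E\otimes\xi)$ is a brane to which Proposition~\ref{prop:points} applies. By \eqref{eq:CO}, the map $\xi\mapsto x(L,E\otimes\xi)$ is the dominant morphism $\check H\to\Spec A_\Delta$ defined by $\rho_E$.

Suppose that $x(L,E\otimes\xi)=x(L,\xi')$ for some $\xi,\xi'\in\check H$, and that $w\ne0$ at this point. The two branes are then isomorphic up to shift. Their Floer groups in both directions lie in nonnegative degrees, so the shift is zero. Thus $\Hom_\pi(\xi',E\otimes\xi)\neq0$, and
\begin{equation}\label{eq:same}
E\otimes\xi\cong\xi' .
\end{equation}
By dominance, such a pair $\xi,\xi'$ exists for every $E$. Hence $F'$ acts trivially in every irreducible finite-dimensional representation. The group $\pi$ is virtually $\Z^d$, so it is residually finite. Therefore $F'=1$.

Now take $E$ trivial. By \eqref{eq:same}, the dominant morphism $\check L\to\Spec A_\Delta$ is injective over $\{w\neq0\}$, so it is birational. Let $\gamma_0$ generate $\ker(\pi\to M)$, and write $\rho(s)=cy^{k\gamma_0}$. Each $\rho(\chi^m)$ is a monomial of degree $m$ times a nonzero rational function of $y^{\gamma_0}$. So the extension of function fields has degree $|k|$, and $k=\pm1$.

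It follows that $\rho(w)=cy^\gamma-1$ is prime. The element $\rho(\chi^m)$ is a unit of $\C[\pi][\rho(w)^{-1}]$, so it has the form \eqref{eq:chart}. The exponent is additive in $m$, and this defines $\nu=\nu_\Delta(L)\in N$. Since $\rho(A_\Delta)\subset\C[\pi]$, formula \eqref{eq:ADelta} gives $\langle m,\nu\rangle\ge\min_\Delta m$ for all $m$. This says that $\nu\in\Delta$.

Finally, $\cO(\cX_\nu^\circ)$ has basis $s^k\chi^mw^{-\langle m,\nu\rangle}$ with $k\in\Z$ and $m\in M$. Up to scalars, $\rho$ maps this basis bijectively to the monomials of $\C[\pi]$.
\end{proof}

\section{The lattice point of an essential Lagrangian}\label{sec:label}

Let $f$ be smooth, and give $\cY_f$ any potential. For a lattice simplex $\Delta\supset P_f$, Proposition~\ref{prop:transport} embeds any regular sublevel set into $W_\Delta$. We call the resulting map $j$ a \emph{transport embedding}. The point $\nu_\Delta(jL)$ could in principle depend on $\Delta$ and $j$. We show that it does not, by expressing differences of such points through Floer cohomology in $\cY_f$.

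\subsection{The relative position of two Lagrangians}

For a nonzero rational function $h$ on an algebraic torus, let $\ell(h)$ be the sum of the coefficients of its divisor on that torus. For $b\in\pi_1(L')$, let $\bar b$ be its image in $M$.

\begin{prop}\label{prop:delta}
Let $L,L'\subset\cY_f$ be essential. For general $\xi\in\check L$ there is exactly one $\xi'\in\check L'$ with $HF^*((L,\xi),(L',\xi'))\neq0$. The assignment $\xi\mapsto\xi'$ is a birational map $\phi_{L,L'}$. There is a unique $\delta(L,L')\in N$ with
\begin{equation}\label{eq:delta}
\ell\bigl(\phi_{L,L'}^*\,y^b\bigr)=\langle\bar b,\delta(L,L')\rangle\qquad\text{for all }b\in\pi_1(L').
\end{equation}
It has the following properties.
\begin{enumerate}
\item We have $\delta(L,L')=\nu_\Delta(jL)-\nu_\Delta(jL')$ for any transport embedding $j$. In particular, $\delta(L,L')+\delta(L',L'')=\delta(L,L'')$.
\item If $L_t,L'_t$ are essential Lagrangians varying continuously in a family $(f_t,\Phi_t)$, then $\delta(L_t,L'_t)$ is constant.
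\end{enumerate}
\end{prop}

\begin{proof}
Compute Floer cohomology in $W_\Delta$, and put $\nu=\nu_\Delta(jL)$ and $\nu'=\nu_\Delta(jL')$. By Proposition~\ref{prop:chart}, the maps from $\check L$ and $\check L'$ to $\Spec A_\Delta$ are isomorphisms over $\{w\ne0\}$. By Proposition~\ref{prop:points}, $\phi_{L,L'}$ exists and is the resulting transition map.

On $\check L'$, the function $y^b$ is a constant times $s^k\chi^{\bar b}w^{-\langle\bar b,\nu'\rangle}$ for some $k$. By \eqref{eq:chart}, its pullback to $\check L$ is a monomial times $\rho_{jL}(w)^{\langle\bar b,\nu-\nu'\rangle}$. As $\rho_{jL}(w)$ is prime, \eqref{eq:delta} holds with $\delta=\nu-\nu'$. Uniqueness follows from the surjectivity of $\pi_1(L')\to M$. A change of spin structure only translates $\check L$ or $\check L'$, so it does not affect $\delta$.

For (2), work near $t_0$ in a regular sublevel set containing both Lagrangians. Embed the nearby sublevel sets into it, as in Section~\ref{sec:A}. The two families become exact isotopies in a fixed Liouville domain. So $\phi_{L_t,L'_t}$ and $b\mapsto\bar b$ do not depend on $t$.
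\end{proof}

\begin{lemm}\label{lem:standard}
If $q$ dominates $f$ at $r$ and $q'$ dominates $f$ at $r'$, then $\delta(L_{f,r},L_{f,r'})=q-q'$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lem:tori} and Proposition~\ref{prop:delta}(2), the left side is independent of the potential. It is also constant along paths of triples $(f,r,r')$ with $f$ smooth.

Fix $q,q'$ and a finite set of exponents containing them. The triples satisfying the two inequalities form an open set. This set is connected. Indeed, we can scale all other coefficients to zero, and then the conditions are convex in $(\log|a_q|,\log|a_{q'}|,r,r')$. The non-smooth $f$ lie in a proper algebraic subset, which the interior of a path can avoid. So the left side depends only on $(q,q')$.

For $q''\in N$, the map $v\mapsto z^{q''}v$ identifies $\cY_f$ with $\cY_{z^{q''}f}$ and preserves the tori $T_{f,r}$. Hence the left side equals $\kappa(q-q')$ for a function $\kappa\colon N\to N$.

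Given finitely many lattice points, there is a smooth polynomial which each of them dominates somewhere: perturb $\sum\tau^{|q|^2}z^q$, for small $\tau>0$. Applying this to three points and using Proposition~\ref{prop:delta}(1), we see that $\kappa$ is additive.

It remains to compute $\kappa$ on a basis. Let $\Delta$ be the unit simplex, so that $W_\Delta=W$. Let $L_{(i)}$ be the standard torus at a point where $q_i$ dominates. Such points form a convex set, so $L_{(i)}$ is well defined up to exact isotopy, and $S_{n+1}$ permutes these tori.

By \eqref{eq:chart}, $\nu_\Delta(L)=q_k$ for the unique $k$ such that $\rho_L(A_{e_k})$ contains no unit. This description is equivariant under $S_{n+1}$. For $n\ge2$, the stabilizer of $i$ fixes no other index, so $\nu_\Delta(L_{(i)})=q_i$. For $n=1$, equivariance shows that the two tori have different labels. Changing the sign $\varepsilon$ exchanges the labels, and we choose it so that $\nu_\Delta(L_{(i)})=q_i$. In all cases $\kappa(q_i-q_0)=q_i-q_0$.
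\end{proof}

\subsection{The invariant $\nu_f$}

\begin{defi}
For an essential $L\subset\cY_f$, choose $q$ dominating $f$ at some $r$, and put
\[
\nu_f(L)=q+\delta(L,L_{f,r}).
\]
\end{defi}

By Lemma~\ref{lem:standard} this does not depend on $(q,r)$, and $\nu_f(L_{f,r})=q$. Domination is an open condition, so Proposition~\ref{prop:delta}(2) shows that $\nu_{f_t}(L_t)$ is constant in families. In particular, $\nu_f$ is invariant under Hamiltonian isotopy.

\begin{prop}\label{prop:inside}
For every transport embedding $j$ into $W_\Delta$ we have $\nu_f(L)=\nu_\Delta(jL)$. Consequently $\nu_f(L)\in P_f$.
\end{prop}

\begin{proof}
On $W_\Delta$, the difference $\nu_\Delta-\nu_{f_\Delta}$ is a constant vector $b$, by Proposition~\ref{prop:delta}(1). Evaluating on the standard tori gives $\Delta+b\subset\Delta$, so $b=0$. Constancy along the family $j_tL$ now gives
\[
\nu_f(L)=\nu_{f_\Delta}(jL)=\nu_\Delta(jL)\in\Delta .
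\]

For any primitive $m\in M$, there is a lattice simplex $\Delta\supset P_f$ with $\min_\Delta m=\min_{P_f}m$. Indeed, extend $m=m_1$ to a basis of $M$, and for a large integer $R$ take
\[
\Delta=\Bigl\{m_i\ge\min_{P_f}m_i\ \text{ for all }i,\quad \sum_i m_i\le R\Bigr\}.
\]
Hence $\langle m,\nu_f(L)\rangle\ge\min_{P_f}m$ for all $m$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:lagrangians}]
Move the Lagrangians into $D_f$ by the Liouville flow, and fix one transport embedding $j\colon D_f\to W_\Delta$. Part (1) follows from Propositions~\ref{prop:virtual} and~\ref{prop:chart}. Part (3) follows from Propositions~\ref{prop:points}, \ref{prop:chart} and~\ref{prop:inside}.

For (2), choose $\xi,\xi'$ corresponding to the same point with $w\ne0$. The two branes are isomorphic up to shift in $W_\Delta$, and hence in $D_f$. Their Floer cohomology therefore has dimension $\dim H^*(L)=2^d$, which gives the intersection bound. Their homology classes agree up to sign over $\C$. They then agree over $\Z$, because $H_d(\cY_f;\Z)$ is torsion-free. Taking $L'$ to be a standard torus shows that the class is nonzero.

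For (4), the standard tori realize the vertices. If $f$ is nondegenerate and $q\in P_f\cap N$, apply Proposition~\ref{prop:transport} to the pair $z^q$, $f$. It carries a standard torus of $\cY_{z^q}$ to an exact torus with $\nu_f=q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
An affine automorphism of $N$ induces an isomorphism of conic bundles. So the existence statement is Proposition~\ref{prop:transport}.

Conversely, let $j\colon D_f\to\cY_g$ be any Liouville embedding. We may assume that $f$ is not a monomial. By \eqref{eq:pi1}, $j$ followed by the projection to $\T$ induces a map $\alpha\colon M\to M$.

Fix an exact torus $L'\subset D_f$. By Theorem~\ref{thm:lagrangians}(1) applied to $jL'$, the map $\alpha$ is surjective, and hence invertible. For any exact torus $L\subset D_f$ we have $\phi_{jL,jL'}=\phi_{L,L'}$, since $j$ preserves Floer cohomology. So \eqref{eq:delta} gives
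\[
\nu_f(L)-\nu_f(L')=\alpha^*\bigl(\nu_g(jL)-\nu_g(jL')\bigr).
\]
Thus a single affine automorphism of $N$ takes $\nu_f(L)$ to $\nu_g(jL)\in P_g$ for all $L$. Every vertex of $P_f$ has the form $\nu_f(L)$, so this automorphism carries $P_f$ into $P_g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torelli}]
Symplectomorphic Liouville manifolds of finite type are exact symplectomorphic \cite[Lem.~11.2]{CE}. So there are Liouville embeddings in both directions. Each polytope is then equivalent to a subpolytope of the other, and counting lattice points shows that they are equivalent. For nondegenerate polynomials the converse follows from step (iii) in the proof of Proposition~\ref{prop:transport}, since the completion does not depend on the potential \cite[Props.~11.8 and 11.22]{CE}.
\end{proof}

The ring of functions of the mirror can also be read off, for every smooth $f$.

\begin{cor}
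For any essential $L\subset\cY_f$, the image of $\rho_L\colon SH^0(\cY_f)\to\C[\pi_1(L)]$ is
\[
\cO(\cX^\circ)=\bigoplus_{m\in M}\chi^m\,w^{-\min_{P_f}m}\,\C[s^{\pm1}].
\]
\end{cor}

\begin{proof}
Let $R$ be the ring of functions on $\check L$ which remain regular on every $\check L'$ under $\phi_{L,L'}$. By \eqref{eq:CO}, the image of $\rho_L$ lies in $R$. For any choice of transport embedding, parts (3) and (4) of Theorem~\ref{thm:lagrangians} identify $R$ with the displayed ring.

Given $m$, choose $\Delta$ with $\min_\Delta m=\min_{P_f}m$. By \eqref{eq:ADelta}, the degree $m$ part of $R$ is then in the image of $SH^0(W_\Delta)$. That restriction map factors through $SH^0(\cY_f)$.
\end{proof}

\subsection{Examples}

\begin{exam}
The polygon of $K_{\bP^2}$ is $\conv\{(1,0),(0,1),(-1,-1)\}$, so $\nu_f$ takes exactly four values on the exact tori of its mirror. This triangle is contained in the polygon of $K_{\mathbb F_1}$. It is not equivalent to a subpolygon of the polygon of $K_{\bP^1\times\bP^1}$, since no proper lattice subpolygon of the latter has an interior lattice point. So the mirror of $K_{\bP^2}$ has a Liouville embedding into the mirror of $K_{\mathbb F_1}$, but not into that of $K_{\bP^1\times\bP^1}$.
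\end{exam}

\begin{exam}\label{ex:segment}
Let $n=2$ and let $g$ be nondegenerate. Then $\cY_k\times\C^*$ has a Liouville embedding into $\cY_g$ exactly when $P_g$ contains $k+1$ collinear lattice points.

Without exactness there is no condition. The domain $D$ of $\cY_k$ has trivial normal bundle in $\C^2\times\C^*$, so a neighborhood of it contains the product of $D$ with a thin annulus. Compact subsets of $\C^2\times\C^*$ embed symplectically into $\C^3$. After rescaling, the domain of $\cY_k\times\C^*$ therefore embeds symplectically into any Darboux ball.
\end{exam}

\begin{exam}
The Newton polytope of $1+z_1+z_2+z_1z_2z_3^k$ is a tetrahedron of normalized volume $k$ whose only lattice points are its vertices. As $k\geq1$ varies, the conic bundles are finite covers of one Weinstein $8$-manifold, and none of them has a Liouville embedding into another.
\end{exam}

\begin{exam}
Let $Y=\{uv=f\}$ be a smooth conic bundle over $\C^a\times(\C^*)^b$ with $a\ge1$. Then $Y$ contains no essential Lagrangian. Indeed, after a translation, the first $a$ coordinates have positive real part on a given closed exact $L$. Apply Lemma~\ref{lem:graft} on the open subset $\cY_f\subset Y$, with $\Psi$ the potential of $Y$. It produces an exact copy of $L$ in $\cY_f$ which does not surject onto $\pi_1(\T)$. By Theorem~\ref{thm:lagrangians}(1), $L$ is not essential. This applies in particular to the Milnor fiber of $uv+h(x)$ for any isolated hypersurface singularity $h$.
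\end{exam}

\end{document}
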